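\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HS}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathsf{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\Ferm}{\operatorname{Ferm}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Slowly decaying potentials on general lattices]{Absence of absolutely
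continuous spectrum for discrete Schr\"odinger operators with slowly decaying
potentials on general lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study difference operators $H_0+V$ on $\ell^2(\Z^d;\C^n)$, $d\ge2$, where only
the size of the long-range potential $V$ is restricted. We assume a nondegeneracy
condition on the Fermi surfaces, which may have several nonconvex sheets. We prove
that a generic $V=o(|x|^{-\rho})$ leaves no absolutely continuous spectrum, for
every $\rho<3/4$ if $d=2,3$ and for every $\rho<1$ if $d\ge4$. This applies to the
whole spectrum of the Laplacian on $\Z^d$, and to low energies on every connected
periodic graph. Thus the lattice analogue of Simon's $L^2$ conjecture fails even in
its pointwise form, and for $d\ge4$ the short-range exponent is sharp.
\end{abstract}

\maketitle

\section{Introduction}

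This article asks how much of the long-range scattering theory on periodic lattices
survives when only the size of the potential is restricted. Tadano \cite{T2}
constructed complete modified wave operators on general lattices for scalar
potentials of order $-\rho$, $\rho>0$, whose differences decay correspondingly
faster (see \cite{N,T1} for primitive lattices). If merely $V(x)=O(|x|^{-\rho})$,
the wave operators exist and are complete for $\rho>1$ \cite{PR}, and in dimension
one the absolutely continuous spectrum is preserved for $\rho>1/2$ \cite{DK,KS}. We
prove that in higher dimensions it can disappear altogether for some $\rho>1/2$, and
that for $d\ge4$ this happens for every $\rho<1$.

Let $d\ge2$ and $\HS=\ell^2(\Z^d;\C^n)$. We consider $H=H_0+V$, where
\[
H_0u(x)=\sum_{x_0\in\Z^d}h(x_0)u(x-x_0).
\]
The $h(x_0)$ are real $n\times n$ matrices, only finitely many of them are nonzero,
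and $h(-x_0)={}^th(x_0)$. The Laplacians of periodic graphs have this form
\cite{AIM}. The potential $V:\Z^d\to\R^n$ acts componentwise and belongs to the
Banach space
\[
X_\rho=\{V\mid \jap{x}^\rho|V(x)|\to0\text{ as }|x|\to\infty\},\qquad
\|V\|_\rho=\sup_x\jap{x}^\rho|V(x)|.
\]
The symbol of $H_0$ is $H_0(\xi)=\sum h(x_0)e^{-ix_0\cdot\xi}$. For
$\Gamma\subset\R$ we write
\[
\Ferm(\Gamma)=\{(\xi,E)\in\T^d\times\Gamma\mid\det(H_0(\xi)-E)=0\}.
\]
Near a point where $E$ is a simple eigenvalue, this set is the graph of a function
$\lambda(\xi)$. There we set $v=\nabla\lambda$, and we denote by $Q$ the restriction
of the quadratic form $\nabla^2\lambda$ to $v^\perp$.

\begin{ass}\label{ass}
$\Gamma$ is open. There is a relatively open set $\mathcal G\subset\Ferm(\Gamma)$
such that the projection of $\Ferm(\Gamma)\setminus\mathcal G$ to $\T^d$ has measure
zero and the following hold on $\mathcal G$.

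(1) $E$ is a simple eigenvalue of $H_0(\xi)$, $v\ne0$, and $Q$ is nondegenerate.

(2) The derivative of $Q/|v|$ along the curves on which $v/|v|$ is constant does not
vanish.

(3) $E$ is not an eigenvalue of $H_0(3\xi)$.

(4) The map $(\xi,E)\mapsto(v,Q)$ is injective.
\end{ass}

Condition (2) says that the shape of the Fermi surface changes with the energy, and
(4) says that distinct waves with the same velocity disperse differently. No
convexity is assumed. Band crossings and points of zero curvature are allowed outside
$\mathcal G$.

We set $\rho_d=3/4$ for $d=2,3$ and $\rho_d=1$ for $d\ge4$. Our main result is as
follows.

\begin{thm}\label{main}
Suppose Assumption \ref{ass}, and let $0<\rho<\rho_d$. Then for all $V$ in a dense
$G_\delta$ subset of $X_\rho$, the operator $H_0+V$ has no absolutely continuous
spectrum in $\Gamma$.
\end{thm}

\begin{cor}\label{cor}
Let $0<\rho<\rho_d$.

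(1) If $H_0$ is the discrete Laplacian on $\Z^d$, then
$\sigma_{\rm ac}(H_0+V)=\emptyset$ for generic $V\in X_\rho$.

(2) If $H_0\ge0$ is the Laplacian of a connected $\Z^d$-periodic graph with finite
quotient, then there is $E_1>0$ such that $H_0+V$ has no absolutely continuous
spectrum in $(0,E_1)$ for generic $V\in X_\rho$.
\end{cor}

\begin{rem}
For such $V$, no choice of modifiers gives isometric intertwining wave operators on
$\Gamma$. Hence the conditions on the differences of $V$ in \cite{T2} cannot be
dropped. For $d\ge4$ the range of $\rho$ is optimal up to the endpoint, by the
short-range theory. We do not treat $\rho=1$, nor $3/4\le\rho<1$ for $d=2,3$.
\end{rem}

Simon \cite[Problem 8]{S2} conjectured that $-\Delta+V$ on $\R^d$ keeps its
absolutely continuous spectrum if $\int\jap{x}^{1-d}|V|^2dx<\infty$; see \cite{D}
for a survey of positive results. For $\rho>1/2$ our potentials satisfy
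$\sum\jap{x}^{1-d}|V(x)|^2<\infty$, so the lattice analogue is false for every
$d\ge2$. In contrast, random potentials of order $-\rho$ on $\Z^2$ do preserve
absolutely continuous spectrum for $\rho>1/2$, by Bourgain \cite{B}. The closest
earlier work is that of Becker and Yang \cite{BY}, who recently disproved Simon's
conjecture in Euclidean space by means of lenses and obtained pure point spectrum.
Our proof shares with theirs the idea of focusing the wave. We know of no earlier
counterexample on a lattice.

The main difficulty on a lattice is the lack of rotational symmetry. Waves leaving in
different directions, or in one direction on different sheets, acquire phases that
depend on the energy in different ways. A wall therefore does not return them to
their source. We construct instead a potential that turns a given outgoing wave into
its complex conjugate, for most energies at once. At distance $r$, a potential of
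size $r^{-\rho}$ can reflect only an energy interval of length about $r^{1-2\rho}$.
So the sheets and the energies must first be sent to different places.

The Baire argument follows Simon \cite{S1}. In Lemma \ref{control} we use a
small-time limit due to Duca and Nersesyan \cite{DN}, together with polynomial
approximation in a parameter as in ensemble control \cite{LK}. Phase conjugation and
chirped gratings are ideas from optics, and \eqref{LZ} is a Landau--Zener model.

The paper is arranged as follows. Section \ref{prelim} contains a way of measuring
errors, a WKB formula, and the key Proposition \ref{key}. That proposition is proved
in the next three sections. We separate the branches of the Fermi surface in Section
\ref{branches}, separate the energies in Section \ref{energies}, and construct the
mirrors in Section \ref{mirrors}. Theorem \ref{main} and Corollary \ref{cor} are
deduced in Section \ref{proof}.

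\section{Preliminaries}\label{prelim}

We fix a compact interval $I\subset\Gamma$ and write $D=-i\nabla$. Symmetric matrices
are identified with bilinear forms.

\subsection{A seminorm for errors}
For a bounded self-adjoint operator $H$ and $\eta>0$, let
$\|g\|_{E,\eta}=\eta^{1/2}\|(H-E-i\eta)^{-1}g\|$. The spectral theorem gives
\begin{equation}\label{basic}
\begin{gathered}
\int_\R\|g\|_{E,\eta}^2dE=\pi\|g\|^2,\qquad \|g\|_{E,\eta}\le\eta^{-1/2}\|g\|,\\
\|(H-E)u\|_{E,\eta}\le\eta^{1/2}\|u\|.
\end{gathered}
\end{equation}
For a family $(e_E)_{E\in\Omega}$ in $\HS$, where $\Omega\subset I$, we set
\[
\N(e)=\sup_{H,\eta}\Big(\int_\Omega\|e_E\|_{E,\eta}^2dE\Big)^{1/2}.
\]
This is a seminorm. It is invariant under complex conjugation and under
multiplication by unimodular functions of $E$.

\begin{lem}\label{loss}
Suppose that $\Omega$ is covered by disjoint subintervals of $I$ of length at least
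$1/L$, on each of which $e_E$ is $C^1$ and
$\|e_E\|+L^{-1}\|\partial_Ee_E\|\le\e L^{-1/2}$. Then $\N(e)\le2(\pi|I|)^{1/2}\e$.
\end{lem}

\begin{proof}
We may assume that each interval $J$ has length at most $2/L$. For $E,E_0\in J$,
\[
\|e_E\|_{E,\eta}\le\|e_{E_0}\|_{E,\eta}+\int_J\|\partial_{E'}e_{E'}\|_{E,\eta}\,dE'.
\]
By Minkowski's inequality and \eqref{basic},
$\int_J\|e_E\|_{E,\eta}^2dE\le4\pi\e^2/L\le4\pi\e^2|J|$. Now sum over $J$.
\end{proof}

\subsection{Outgoing waves}
By Assumption \ref{ass} (1), $E$ and $v/|v|$ are local coordinates on $\mathcal G$.
Near a given direction we take that direction as the $z$-axis and write
$x=z(1,\omega)$ with $\omega\in\R^{d-1}$. A \emph{branch} is a smooth function
$\xi(E,\omega)$ with $(\xi,E)\in\mathcal G$ and
\[
v(\xi)=c^{-1}(1,\omega),\qquad c=c(E,\omega)>0 .
\]
Let $w$ be a smooth unit eigenvector along the branch. For $k\in\R^{d-1}$ put
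$k^\sharp=(-\omega\cdot k,k)\in v^\perp$, and define
\[
\phi(E,x)=x\cdot\xi(E,\omega),\qquad K(k,k)=c\,Q(k^\sharp,k^\sharp).
\]
Differentiating the defining relations, we find
\begin{equation}\label{eik}
\nabla_x\phi=\xi,\qquad\partial_E\phi=cz,\qquad
(k\cdot\nabla_\omega)\xi=(K^{-1}k)^\sharp .
\end{equation}
By Assumption \ref{ass}, $K$ is invertible and $\partial_EK\neq0$. Moreover, for
fixed $\omega$ the pair $(c,K)$ determines the branch and the energy.

We call $g\in\HS$ \emph{admissible} if its Fourier transform is a finite sum of terms
$a(\xi)w(\xi)$, where $a$ is smooth and compactly supported in a small piece of
$\mathcal G$. Such vectors are dense in $E_{H_0}(\Gamma)\HS$. Fix one of them and let
\[
u^0_E=(H_0-E-i0)^{-1}g=i\int_0^\infty e^{isE}e^{-isH_0}g\,ds .
\]
The points of $\mathcal G$ with a given direction $v/|v|$ form a curve on which $E$
is a local coordinate. The supports above meet this curve inside finitely many arcs,
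and the arcs persist for nearby directions. Hence the sphere of directions is covered
by finitely many charts, each carrying finitely many disjoint branches $\xi_\beta$
defined for $E$ in compact intervals $I_\beta$. In each chart, stationary phase in
$(s,\xi)$ gives
\begin{equation}\label{far}
u^0_E(x)=\sum_\beta z^{-\frac{d-1}2}e^{i\phi_\beta}
\big(a_\beta(E,\omega)w_\beta+r_\beta(E,x)\big)+O(z^{-\infty}).
\end{equation}
Here $a_\beta$ is smooth, $r_\beta$ is a symbol of order $-1$ in $x$ depending
smoothly on $E$, and both vanish near the ends of $I_\beta$.

The following proposition is the core of the paper.

\begin{prop}\label{key}
Let $g$ be admissible and $\e>0$. There is $C_\e$ such that for all large $R$ there
are $T\ge R$, a set $\Omega\subset I$ with $|I\setminus\Omega|\le\e$, and a
measurable unimodular function $\zeta_0$ on $\Omega$ with the following property. Let
$\alpha\in\R$ and $\zeta=e^{-i\alpha}\zeta_0$. Then there are a finitely supported
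potential $W$ and vectors $u_E$, $E\in\Omega$, such that
\begin{gather*}
u_E=\Re(\zeta u^0_E)\ \text{ for }|x|\le R,\qquad\|u_E\|\le C_\e T^{1/2},\\
(H_0+W-E)u_E=\Re(\zeta g)+e_E+e_E',\qquad\N(e)\le\e .
\end{gather*}
Moreover $\|W\|_\rho+T^{1/2}\sup_E\|e_E'\|\to0$ as $R\to\infty$, uniformly in
$\alpha$.
\end{prop}

It suffices to prove this with $C\e$ in place of $\e$. Below, $C$ is independent of
$\e$, while $C_\e$ may depend on $\e$. After $\e$ we shall choose a small number
$b_0$, and finally we let $R\to\infty$. Until $b_0$ is fixed, $C$ and $C_\e$ do not
depend on it. Errors of norm $O(R^{-\infty})$ are put into $e'$ without comment.

\subsection{Parameters and WKB calculus}
Let $p=1$ if $d\le3$ and $p=2$ if $d\ge4$, so that $\rho_d=(2+p)/4$. We fix
$\gamma_0$ with $\max(1/3,2\rho-1)<\gamma_0<p/2$, and then $M\ge1$ with
\begin{equation}\label{M}
3M\gamma_0>M+1,\qquad M\gamma_0>(2\rho-1)(M+1).
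\end{equation}
Let $\kappa=(1-\rho)/4$. We choose $\delta\in(0,1/8]$ so small that
$\gamma:=(2/p+6\delta)^{-1}\ge\gamma_0$ and $M\delta/\kappa$ is less than a small
absolute constant. We set
\[
\Lambda=R^{7M\delta},\qquad\Theta=R^\kappa .
\]
The exponents in powers $\Lambda^C$ below are absolute constants, so that
$\Lambda^C/\Theta\le R^{-\kappa/2}$.

We use the scaled variables $t=z/R$ and $y=R^{1/2}\omega$. Put $y'=y$ if $p=1$, and
$y'=(y_2,\dots,y_{d-1})$ if $p=2$. Consider functions of $(t,y,E)$, with $t$ in a
dyadic range and $E$ in an interval $J$. We write $a\in S(\h)$ if every product of
$l\ge0$ of the vector fields
\[
t\partial_t,\qquad t^{-1/2}\partial_{y'},\qquad|J|\partial_E,\qquad
\text{and }\ \partial_{y_1}\ \text{ if }p=2,
\]
applied to $a$, is bounded by $C_l\Lambda^l\h$. Here $C_l$ is independent of $R$ and
of the dyadic range, but may depend on $\e$ and $b_0$. Each derivative $\partial_x$
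then costs a factor $\Lambda z^{-1/2}$, and a radial derivative costs $\Lambda/z$. We
let $H_0$ act on functions on $\R^d$ by the same formula as before, and restrict to
$\Z^d$ at the end. For a given branch, let
\[
P^U=-i\partial_t+\tfrac12t^{-2}K(D_y,D_y)+c\,U(t,y).
\]

\begin{lem}\label{wkb}
There is a linear map $\E$, which does not enlarge supports, such that for scalar
$\psi\in S(\h)$ and $U\in S(\Lambda/t)$,
\begin{align*}
\E\psi&=z^{-\frac{d-1}2}e^{i\phi}\big(w\psi+S(\Lambda z^{-1/2}\h)\big),\\
(H_0+R^{-1}U-E)\E\psi&=z^{-\frac{d-1}2}e^{i\phi}
\big((Rc)^{-1}wP^U\psi+S(\Lambda^Cz^{-3/2}\h)\big).
\end{align*}
\end{lem}

\begin{proof}
Let $m(\xi)$ be smooth and periodic, $\Phi$ homogeneous of degree one, and
$a\in S(\h)$. Taylor's formula gives
\begin{equation}\label{taylor}
\begin{split}
e^{-i\Phi}m(D)e^{i\Phi}a={}&ma+\nabla m\cdot Da+\tfrac12\nabla^2m(D,D)a\\
&-\tfrac i2\operatorname{tr}(\nabla^2m\nabla^2\Phi)a+S(\Lambda^3z^{-3/2}\h),
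\end{split}
\end{equation}
where $m$ and its derivatives are evaluated at $\nabla\Phi$. For $m=H_0$ the support
grows only by a bounded distance. Define $\E\psi$ as $e^{i\phi}$ times the four
explicit terms, with $m=w$, $\Phi=\phi$ and $a=z^{-(d-1)/2}\psi$.

Since $H_0w=w\lambda$ near the branch, the expansions of $H_0(D)w(D)$ and
$w(D)\lambda(D)$ agree. So it remains to evaluate \eqref{taylor} for $m=\lambda-E$.
The first term vanishes. We have
$\operatorname{tr}(\nabla^2\lambda\nabla^2\phi)=\operatorname{div}_xv=(d-1)/(cz)$,
and so the fourth term cancels the radial derivative of $z^{-(d-1)/2}$. Finally,
$v\cdot\nabla_x=(Rc)^{-1}\partial_t$ and $\nabla_xy_i=R^{1/2}z^{-1}e_i^\sharp$. These
two identities produce the first two terms of $P^U$.
\end{proof}

\section{Separation of the branches}\label{branches}

\subsection{A control lemma}
Fix $\chi\in C_c^\infty((-\frac12,\frac12)^{d-1};[0,1])$ such that the $L^2$ norm of
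$1-\chi$ on the unit cube is at most $\e$. We give the torus $(\R/L\Z)^{d-1}$ its
normalized measure.

\begin{lem}\label{control}
Let $\mathcal S$ be a finite disjoint union of compact intervals. Let
$s\mapsto(c_s,K_s)$ be smooth and injective on $\mathcal S$, with $c_s>0$ and $K_s$
invertible. Let $\sigma>0$, and let $y_s$ be locally constant with
$y_s+[-\frac\sigma2,\frac\sigma2]^{d-1}\subset(-\frac L2,\frac L2)^{d-1}$. Given
$0<t'<t''$, there are a real smooth $U$ on the torus, supported in $t'<t<t''$, and a
real smooth $\varphi_0(s)$ such that the solution of $P_s^U\psi_s=0$, $\psi_s(t')=1$,
satisfies
\[
\big\|\psi_s(t'')-e^{i\varphi_0(s)}(L/\sigma)^{\frac{d-1}2}
\chi((\cdot-y_s)/\sigma)\big\|\le2\e,\qquad s\in\mathcal S.
\]
\end{lem}

\begin{proof}
We use $-1/t$ as time, which removes the factor $t^{-2}$. Constants are stationary
when $U=0$, so we may act during a short time only. Piecewise smooth controls are
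allowed, by approximation in $L^1_tL^\infty_y$.

Let $\mathcal U$ be the set of strongly continuous families $(T_s)$ of unitaries that
are strong limits, uniformly in $s$ and up to continuous scalar phases, of propagators
over arbitrarily short times. This set is closed under products and under such limits.
Let $\mathcal F$ consist of the real continuous $f(s)$ such that
$e^{if(s)h(y)}\in\mathcal U$ for all real smooth $h$. It is a closed linear space. It
contains $c$, as one sees by applying $U=-Nh$ during a time $1/N$.

\textbf{Step 1.} Let $k\in(2\pi/L)\Z^{d-1}$, $\varkappa=\frac12K_s(k,k)$ and
$\mu>2\max|\varkappa|$. We claim that
$f_*=2c^2\varkappa/(\varkappa^2-\mu^2)\in\mathcal F$. For a large integer $N$ and
$0\le\tau\le1/N$, take
\[
U=2N^{3/2}h(y)\cos\Xi,\qquad\Xi=Nk\cdot y-N^2\mu\tau .
\]
For a smooth initial value $a$, consider $\sum_{|m|\le2}a_me^{im\Xi}$, where
\[
a_0=e^{iN\tau f_*h^2}a,\qquad
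a_{\pm m}=-\frac{N^{-1/2}c\,h\,a_{\pm(m-1)}}{m^2\varkappa\mp m\mu}\quad(m=1,2).
\]
The terms of order $N^{3/2}$ and $N$ in the equation cancel, and the residual is
$O(N^{1/2})$. By Duhamel's formula, $e^{if_*h^2}\in\mathcal U$. Every smooth real
function is a smooth square minus a constant, so the claim follows.

\textbf{Step 2.} If $S$ is a finite sum of products $f(s)h(y)$ with $f\in\mathcal F$,
then
\[
e^{-iS/\sqrt\tau}e^{-i\tau K(D,D)/2}e^{iS/\sqrt\tau}
=e^{-\frac i2K(\sqrt\tau D+\nabla S,\sqrt\tau D+\nabla S)}
\longrightarrow e^{-\frac i2K(\nabla S,\nabla S)}
\]
as $\tau\to0$, and so the limit lies in $\mathcal U$. Let $f_1,f_2\in\mathcal F$ and
$F=Nf_1+f_2h/N$. We apply this to $S=F\cos(k\cdot y)$ and to $S=F\sin(k\cdot y)$. The
two expressions $K(\nabla S,\nabla S)$ add up to
\[
K(\nabla F,\nabla F)+F^2K(k,k)=N^2f_1^2K(k,k)+2f_1f_2K(k,k)h+O(N^{-2}).
\]
The first term on the right is independent of $y$. Hence $f_1f_2K(k,k)\in\mathcal F$.

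Thus $\mathcal F$ is a module over the unital algebra generated by the functions
$fK(k,k)$, $f\in\mathcal F$. This algebra contains $c\varkappa$ and
$c^2\varkappa^2/(\varkappa^2-\mu^2)$ for all $k$. These functions determine $cK$, then
$\varkappa^2$ when $\varkappa\neq0$, and therefore $(c,K)$. By the Stone--Weierstrass
theorem, $\mathcal F$ contains every real continuous function. Consequently
$e^{iS}\in\mathcal U$ for every real continuous $S(s,y)$.

\textbf{Step 3.} Let $S_0$ be smooth and equal, near $\supp\chi(\cdot/L)$, to a
quadratic polynomial with $K_s\nabla S_0=y_s+(\sigma/L-1)y$. The rays
$y+\theta K_s\nabla S_0(y)$, $0\le\theta\le1$, stay in the fundamental cube and do not
cross. The WKB method gives a real smooth $S_1$ such that
\[
e^{-iS_1/\tau}e^{-i\tau K_s(D,D)/2}e^{iS_0/\tau}\chi(\cdot/L)
=(L/\sigma)^{\frac{d-1}2}\chi((\cdot-y_s)/\sigma)+O(\tau).
\]
Both multiplication operators belong to $\mathcal U$, and
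$\|1-\chi(\cdot/L)\|\le\e$. It remains to smooth the scalar phase.
\end{proof}

\subsection{Decomposition into beams}
Let $\J_0$ be a family of disjoint closed intervals of length $b_0$, called
\emph{windows}, which cover $I$ up to measure $\e$. We set
\[
N_0=b_0^{-\delta},\qquad\sigma_0=N_0^{-2},\qquad t_0=N_0^6 .
\]
For a direction $\omega_*$, let $\mathcal S$ be the set of pairs $(\beta,E)$ such that
$E$ lies in a window on which $a_\beta\not\equiv0$. We apply Lemma \ref{control} with
$\sigma=\sigma_0$, $t'=t_0/4$ and $t''=t_0/2$. We take one point $y_s$ for each branch
and window. These points are chosen at distance at least $C_0$ from each other and
from the boundary of the cube, which is possible for large $L$. The constant $C_0$ is
specified in Section \ref{energies}.

The same $U$ and $\varphi_0$ work, with error $3\e$, for all directions near
$\omega_*$. By compactness, the sphere is divided, up to a null set, into finitely
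many disjoint open patches, each with its own control $U$. In the cone over a patch we
set $W=R^{-1}U(t,y)$ for $t\le t_0$. Let $\psi_\beta^{\rm per}(t,y;E,\omega)$ be the
periodic solution with coefficients frozen at $\omega$ and with value $1$ for
$t\le t_0/4$. Let $\tilde a_\beta$ be $a_\beta$ times a cutoff in $\omega$, supported
inside the patches, such that $\sup_E\|\tilde a_\beta-a_\beta\|_{L^2(d\omega)}\le\e$.

Let $\theta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For
$E$ in a window and $t\le t_0/2$, define
\[
u^+=(1-\theta(|x|/R))u^0_E+\theta(|x|/R)\sum_\beta
\E_\beta[\tilde a_\beta\psi_\beta^{\rm per}].
\]
For $t_0/2\le t\le t_0$, we interpolate by means of $\theta(2t/t_0)$ between
$\tilde a_\beta\psi_\beta^{\rm per}$ and a sum of \emph{beams}
\begin{equation}\label{beam}
A\,e^{i\varphi_0}\sigma_0^{-\frac{d-1}2}\chi((y-y_s)/\sigma_0),
\end{equation}
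one in each period cell of the variable $y$. Here $y_s$ is translated to that cell,
and $A$ is $L^{(d-1)/2}$ times the value of $\tilde a_\beta$ at the centres of the
cell and of the window.

We estimate the error $(H_0+W-E)u^+-g$ on $t\le t_0$ by Lemmas \ref{loss} and
\ref{wkb}. All amplitudes are smooth functions of $(t,y,E,\omega)$ with bounds
independent of $R$, and $\partial_E\phi=cz$. By \eqref{far}, the first cutoff
contributes $C\e+o(1)$ to $\N$. Derivatives in the slow variable $\omega=R^{-1/2}y$
contribute $o(1)$. For $t\ge t_0/2$, applying $P^0$ to \eqref{beam} gives a term of
relative size $C_\e t^{-2}\sigma_0^{-2}\le C_\e N_0^{-2}/t$. Hence the two amplitudes
that we interpolate differ in $L^2(d\omega)$ by at most
$C\e+Cb_0+C_\e N_0^{-2}+o(1)$. Altogether,
\begin{equation}\label{err1}
\N(\text{error on }t\le t_0)\le C\e+Cb_0+C_\e N_0^{-2}+o(1).
\end{equation}

From now on each beam is continued separately, and different beams have disjoint
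supports. For each window we have $\sum|A|^2\le CR^{(d-1)/2}$. Lemma \ref{loss}, with
$L\asymp z$, therefore gives the following rule.

\smallskip
\noindent\textbf{Summation rule.} \emph{Suppose that on a dyadic range of $t$, and on
energy intervals of length at least $1/z$, each beam produces an error
$Az^{-(d+1)/2}e^{i\phi}e$. Suppose that $e$ is supported in a box of $y$-volume at
most $C_\e\h^{-2}$, and that $|e|+z^{-1}|\partial_Ee|\le\e'\h$. Then the total error
has $\N\le C_\e\e'$.}
\smallskip

The boxes that occur have sides at least of order $z^{1/2}$ in the variable $x$. Sums
over the lattice are thus bounded by the corresponding integrals.

\section{Separation of the energies}\label{energies}

For $j\ge0$ we set
\[
N_j=2^{\delta j}N_0,\quad\ell_j=2^{-\lfloor j/p\rfloor},\quad
\sigma_j=2^{-j/p}N_j^{-2},\quad t_j=2^{2j/p}N_j^6 .
\]
We obtain $\J_{j+1}$ from $\J_j$ as follows. From each $J\in\J_j$, of length $b_j$,
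delete the open middle part of length $b_j/N_j$. This leaves a lower interval $J_-$
and an upper interval $J_+$. The deleted energies have total measure at most $C/N_0$,
and
\begin{equation}\label{scales}
\begin{gathered}
b_j\asymp2^{-j}b_0,\qquad b_j\le N_j^{-8},\qquad 2\le t_{j+1}/t_j\le8,\\
t_j\sigma_j^2=N_j^2,\qquad t_j\ell_j^2\asymp N_j^6 .
\end{gathered}
\end{equation}
Also $b_j\asymp t_j^{-\gamma}$, with constants depending on $b_0$. We stop at the last
index $j_*$ with $t_{j_*}\le R^M$. Then $N_j^6\le\Lambda$ for $j\le j_*$.

\subsection{The paraxial construction}
Fix a beam, and move the origin of $y$ to its centre. Let $K(E)$ and $c(E)$ be the
coefficients in its central direction. At the centre of the window, the forms $K^{-1}$
and $\partial_EK^{-1}$ are nonzero. So we can choose a unit vector $e_1$ on which both
are bounded away from zero, uniformly by compactness. We complete $e_1$ by a basis of
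its $K^{-1}$-orthogonal complement, and use the corresponding linear coordinates. This
does not affect the formulas of Section \ref{prelim}. On the window we then have
\begin{equation}\label{offdiag}
K_{1i}(E)=O(b_0),\qquad i>1 .
\end{equation}
The change of coordinates has bounded distortion. We choose $C_0$ so that the unit
cubes around different beams are disjoint, and we keep the name $\chi$ for the
transformed profile.

To each $J\in\J_j$ inside the window we attach a box $B_J$ with centre $y_J$. For
$j=0$ it is the unit cube. The boxes $B_{J_\pm}$ are the two halves of $B_J$ in a
direction $e$. Here $e=e_1$ if $p=1$, while $e$ alternates between $e_2$ and $e_3$ if
$p=2$. The side of $B_J$ in the direction $e$ is $\ell_j$. Let
\[
a(y;Y,\sigma)=\begin{cases}
\sigma^{-\frac{d-1}2}\chi((y-Y)/\sigma),&p=1,\\
\sigma_0^{-\frac12}\sigma^{-\frac{d-2}2}\chi(y_1/\sigma_0,(y'-Y)/\sigma),&p=2,
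\end{cases}
\]
and let $a_J=a(\cdot\,;y_J',\sigma_j)$ and $\h=\sup a_J$. For $J\in\J_j$ with midpoint
$E_J$, we put
\[
E_*=\max J+b_j,\qquad\nu(E)=\frac{b_j}{E_*-E}\in[\tfrac12,1].
\]

\begin{lem}\label{split}
Let $J\in\J_j$ and $\varsigma\in\{1,-1\}$. On the region $t_j\le t\le t_{j+1}$,
$y\in B_J$, $|y'-y_J'|\le\ell_j$, there are real functions $U_0,U_1$ of $(t,y)$ and
amplitudes $\psi\in S(\h)$, for $E\in J_\pm$, with the following properties.

(1) $\psi=a_J$ near $t_j$, and $\psi=e^{i\varphi(E)}a_{J_\pm}$ near $t_{j+1}$, where
$|(b_j\partial_E)^l\varphi|\le C_lN_j^6$.

(2) $U_0$ and $U_1$ vanish near $t_j$ and $t_{j+1}$, and are bounded by $C\ell_j^2$.
Near $\supp\psi$ we have $U_0\in S(\Lambda/t)$. Moreover $\varsigma U_1$ is the square
of a real function in $S((\Lambda/t)^{1/2})$.

(3) $|P^{U_0+\nu U_1}\psi|\le C_\e N_j^{-2}\h/t$, where $P$ has the coefficients
$K(E)$ and $c(E)$.
\end{lem}

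\begin{proof}
Let $\sigma(t)\asymp\sigma_j$ pass from $\sigma_j$ to $\sigma_{j+1}$. Let $F_1$ rise
from $0$ to $\ell_j/4$ during the first third of $[t_j,t_{j+1}]$, and return to $0$
during the last third. Let $F_2$ rise from $0$ to $\ell_j/4$ during the middle third.
All three functions are constant near the ends and vary on the scale $t_j$. For
$E\in J_\pm$, set
\[
Y=y_J'+\big((\nu(E)-\nu(E_J))F_1\pm F_2\big)e,\qquad a=a(\cdot\,;Y,\sigma).
\]
Then $|Y-y_J'|\le3\ell_j/8$. Since $\pm(\nu(E)-\nu(E_J))\ge1/(8N_j)$ and
$\sigma_j\le\ell_jN_j^{-2}$, the support of $a$ lies well inside $B_{J_\pm}$ after the
first third.

Let $K'$ be the block of $K(E_J)$ belonging to $y'$. It is invertible, by
\eqref{offdiag}. With a dot denoting $\partial_t$, let
\[
S=t^2K'^{-1}\Big(\dot Y+\frac{\dot\sigma}{2\sigma}(y'-Y),\,y'-Y\Big).
\]
The vector field $t^{-2}K'\nabla S=\dot Y+(\dot\sigma/\sigma)(y'-Y)$ transports the
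density $a^2$. A direct computation gives
\begin{align*}
\dot S+\frac{K'(\nabla S,\nabla S)}{2t^2}
={}&\frac{\partial_t(t^2\dot\sigma)}{2\sigma}K'^{-1}(y'-Y,y'-Y)\\
&+K'^{-1}\big(\partial_t(t^2\dot Y),y'-Y\big)-\frac{t^2}2K'^{-1}(\dot Y,\dot Y).
\end{align*}
As $Y$ is affine in $\nu$, the right side equals $-c(E_J)(U_0+\nu U_1)+\beta(t,E)$.
Here $U_0$ and $U_1$ are independent of $E$ and vanish at $y'=y_J'$, and $\beta$ is a
polynomial in $\nu$. The functions $U_0$, $U_1$ and the coefficients of $\beta$ are
$O(\ell_j^2)$.

The function $U_1$ does not depend on the sign $\pm$, and $U_0$ does not depend on it
during the first third. So we may use the formula with sign $\pm$ on $B_{J_\pm}$.
Next, let $f(t)$ be a cutoff equal to $1$ on $\supp F_1$. We add
$\varsigma C\ell_j^2f^2$ to $U_1$, with $C$ large, and change $\beta$ accordingly.
This gives (2).

Put $\psi=a\exp i(S-\int_{t_j}^t\beta)$. Then (1) holds, and $\psi\in S(\h)$ by
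\eqref{scales}. The eikonal and transport equations hold exactly for the coefficients
$K'$ and $c(E_J)$. So only three errors remain in (3). We give their sizes relative to
$\h$, using $|\nabla S|\le Ct\ell_j$. The term $t^{-2}K(D,D)a$ is
$O(t^{-2}\sigma_j^{-2})$. Replacing $E_J$ by $E$ in the coefficients costs
$O(b_jN_j^6/t)$. If $p=2$, the terms $t^{-2}K_{1i}\,\partial_iS\,\partial_1a$ are
$O(b_0N_0^2\ell_j/t)$, by \eqref{offdiag}. Each of these is $O(N_j^{-2}/t)$, because
$\delta\le1/8$.
\end{proof}

\subsection{Realization by gratings}
The term $\nu(E)U_1$ depends on the energy, so it is not a potential. We now produce
it as the second order effect of an oscillating potential. We write $b=b_j$.

\begin{lem}\label{grating}
For a suitable sign $\varsigma$ there is a real function $W$, independent of $E$, on
the region of Lemma \ref{split}, such that
\begin{equation}\label{Wbound}
|W|\le C\Lambda/z+C\Lambda\Theta R^{-1}(b/t)^{1/2}
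\end{equation}
and the following holds. For $E\in J_\pm$ there is $u$, supported within a bounded
distance of $\supp\psi$ and equal to $\E\psi$ near $t_j$ and $t_{j+1}$, such that
$|u|\le C_\e z^{-(d-1)/2}\h$ and
\[
(H_0+W-E)u=z^{-\frac{d+1}2}e^{i\phi}e,\qquad
|e|+z^{-1}|\partial_Ee|\le C_\e N_j^{-2}\h+O(R^{-\kappa/2})\h .
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} Let $\omega_e$ be the direction with scaled coordinate
$y_J+\Theta e_1$, and let $\vartheta=\Theta R^{-1/2}\le1/\Theta$. We set
\[
\Psi(x)=x\cdot\xi(E_*,\omega_e)-\phi(E_*,x),\qquad
\xi_m=\nabla\phi+m\nabla\Psi,\qquad\Delta_m=\lambda(\xi_m)-E .
\]
Only a bounded range of integers $m$ will occur. Let $k=K(E_*)^{-1}e_1$ and
$\varkappa(E)=K(E)(k,k)$. By the choice of $e_1$, both $\varkappa(E_*)$ and
$\varkappa'(E_*)$ are bounded away from zero.

By \eqref{eik},
$\nabla\Psi=\xi(E_*,\omega_e)-\xi(E_*,\omega)=\vartheta(k^\sharp+O(\Lambda/\Theta))$.
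The two points here lie on the same Fermi surface, and hence
$(1,\omega)\cdot\nabla\Psi=-\frac12\vartheta^2(\varkappa(E_*)+O(\Lambda/\Theta))$.
Taylor's formula now gives
\[
\Delta_m=\frac{\vartheta^2}{2c}
\big(m^2\varkappa(E)-m\varkappa(E_*)+O(\Lambda/\Theta)\big),
\]
and the remainder obeys the same bound after differentiation in $E$ or $y$. Moreover,
$\Delta_1$ vanishes identically at $E=E_*$. Therefore
\begin{equation}\label{detuning}
\begin{gathered}
\Delta_1=-\frac{\vartheta^2}{2c}\varkappa'(E_*)(E_*-E)
\big(1+O(b)+O(\Lambda/\Theta)\big),\\
|\Delta_m|\asymp\vartheta^2\qquad(m\ne0,1).
\end{gathered}
\end{equation}
We take $\varsigma$ to be the sign of $\varkappa'(E_*)$, and define $q$ and $W$ by
\[
q^2=\frac{\vartheta^2b\,\varkappa'(E_*)U_1}{2c(E_J)R},\qquad
W=R^{-1}U_0+2q\cos\Psi .
\]
Let $\Delta=b\vartheta^2$. Then $q\in S(\Lambda(\Delta/z)^{1/2})$, which gives
\eqref{Wbound}. By \eqref{detuning},
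\begin{equation}\label{effective}
-q^2(\Delta_1^{-1}+\Delta_{-1}^{-1})
=R^{-1}\nu U_1\big(1+O(b)+O(\Lambda/\Theta)\big).
\end{equation}

\textbf{Step 2.} We look for $u=z^{-(d-1)/2}e^{i\phi}\sum_me^{im\Psi}\psi_m$, where
the term $m=0$ is $\E\psi$. The harmonics $m\neq0$ of the equation read
\begin{equation}\label{harm}
(H_0(\xi_m)-E)\psi_m+(\mathcal B\psi_\bullet)_m=-q\psi_0\,\delta_{|m|,1}.
\end{equation}
The operator $\mathcal B$ acts on sequences $\psi_\bullet=(\psi_m)_{m\ne0}$. By
\eqref{taylor}, it is the sum of $\nabla H_0(\xi_m)\cdot D$, an operator that gains a
factor $\Lambda^2/z$, and the couplings $q\psi_{m\pm1}$.

Let $\Pi_m$ be the eigenprojection at $\xi_m$, and let
$G_m=|\Delta_m|^{-1/2}\Pi_m+1-\Pi_m$. Then $(H_0(\xi_m)-E)^{-1}=G_mZ_mG_m$ with
$Z_m\in S(1)$. We claim that
\begin{equation}\label{gain}
G\mathcal BG:\ S(\h)\to S(\Lambda^C\Theta^{-1}\h).
\end{equation}
We have $|\Delta_m|\gtrsim\Delta$ and $z\Delta=tb\Theta^2\ge\Theta^2/\Lambda$. The
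terms of size $\Lambda^2/z$ and the couplings $q$ contribute at most
$\Lambda^C(z\Delta)^{-1/2}$. The same is true of the blocks of $\nabla H_0\cdot D$
that involve $1-\Pi_m$. Since $\Pi_m\nabla H_0\Pi_m=v(\xi_m)\Pi_m$ and
$\nabla_x\Pi_m=O(1/z)$, it remains to estimate $|\Delta_m|^{-1}v(\xi_m)\cdot D$.

Radial derivatives cost $\Lambda/z$ and are harmless. If $m\ne1$, then $v(\xi_m)$ is
radial up to $O(\vartheta)$. The resulting factor is
$\Lambda z^{-1/2}/\vartheta\le\Lambda/\Theta$. For $m=1$ we use
\[
v(\xi_1)=v(\xi(E_*,\omega_e))+\big[v(\xi(E,\omega))-v(\xi(E_*,\omega))\big]
+O(b\vartheta).
\]
The bracket is radial, and the remainder again gives the factor $\Lambda/\Theta$. The
first term is parallel to $(1,\omega_e)$, and
\[
(1,\omega_e)\cdot\nabla_x=R^{-1}\partial_t+z^{-1}(y_J-y)\cdot\nabla_y
+z^{-1}\Theta\,\partial_{y_1}.
\]
The first two terms cost $\Lambda^2/z$, because $|y'-y_J'|\le\Lambda t^{-1/2}$ and $y$
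is bounded. The derivative $\partial_{y_1}$ costs $\Lambda t^{1/2}$ if $p=1$, and
$\Lambda$ if $p=2$. By \eqref{scales}, this is at most $\Lambda^2tb$ in both cases. So
the last term gives the factor $\Lambda^2tb\,\Theta/(z\Delta)=\Lambda^2/\Theta$. This
proves \eqref{gain}.

\textbf{Step 3.} We solve \eqref{harm} by a truncated Neumann series. By \eqref{gain},
each term gains a factor $R^{-\kappa/2}$. Since $z\le R^{M+1}$, a fixed number of
terms leaves a residual in $S(z^{-2}\h)$. All $\psi_m$ with $m\neq0$ are $o(\h)$, and
\[
\psi_{\pm1}=-\frac{q}{\Delta_{\pm1}}\,w\psi
+S\big(\Lambda^C\Theta^{-1}(z\Delta)^{-1/2}\h\big).
\]
The harmonic $m=0$ of $(H_0+W-E)u$ consists of $(H_0+R^{-1}U_0-E)\E\psi$ and the term
$q(\psi_1+\psi_{-1})$. By Lemma \ref{wkb} and \eqref{effective}, its amplitude is
\[
(Rc)^{-1}wP^{U_0+\nu U_1}\psi+O(bN_j^6)\,\h/z+O(\Lambda^C/\Theta)\,\h/z .
\]
Here we have frozen $\omega$ in the coefficients, at a cost $\Lambda^CR^{-1/2}\h/z$.
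The bound for $e$ follows from Lemma \ref{split} (3) and \eqref{scales}. Finally,
$\Psi$ does not depend on $E$, so
$|\partial_Ee|\le\Lambda^C\h/b\le R^{-1/2}z\h$.
\end{proof}

We apply Lemma \ref{grating} to every beam and every $J\in\J_j$, $j<j_*$, and set
$W=0$ outside the regions used. These regions are disjoint. This continues $u^+$ up to
$t=t_{j_*}$. There are $O(\log R)$ stages, so the summation rule gives
\begin{equation}\label{err2}
\N(\text{error on }t_0\le t\le t_{j_*})\le C_\e N_0^{-2}+o(1).
\end{equation}
For $E\in J\in\J_{j_*}$, each beam ends in the form
\begin{equation}\label{final}
\E\big[\,|A|e^{i\varphi(E)}a_J\big],\qquad
|\partial_E^l\varphi|\le C_l\Lambda b_{j_*}^{-l}\quad(l\ge1).
\end{equation}
The real function $\varphi$ now collects all scalar phases. It differs from beam to
beam, but the intervals $J$ are the same for all beams.

\section{Construction of the mirrors}\label{mirrors}

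\subsection{A model equation}

\begin{lem}\label{model}
Let $h_0\ge1$. Let $h\in C_c^\infty(\R;[0,h_0])$ equal $h_0$ on $[-2h_0,2h_0]$ and
satisfy $\int|h'|\le2h_0$. Then the equation
\begin{equation}\label{LZ}
\fa'(s)=-ih(s)e^{is^2}\,\overline{\fa(s)}
\end{equation}
has a solution with $|\fa(-\infty)|=1$, $|\fa(+\infty)|\le e^{Ch_0-h_0^2}$ and
$\sup|\fa|\le C(h_0)$. The constant $C$ is absolute.
\end{lem}

\begin{proof}
The function $B=e^{-is^2/2}\fa$ satisfies $B'=-isB-ih\bar B$. Let
$F=s|B|^2+h\Re B^2$. Then
\[
F'=|B|^2+h'\Re B^2,\qquad(\Im B^2)'=-2s\Re B^2-2h|B|^2 .
\]
For $|s|\ge2h_0$ we have $|F/s|\asymp|B|^2$ and
$(\log|F/s|)'=O(h_0s^{-2}+|h'|/|s|)$, which has a bounded integral. For
$h_0+1\le|s|\le2h_0$ we have $|B|^2\le|F|\le3h_0|B|^2$ and $|F'|\le|F|$. Everywhere,
$|\fa'|\le h_0|\fa|$. Hence $|B|$ varies by a factor at most $e^{Ch_0}$ on each of the
half-lines $\pm s\ge h_0$.

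Now take the solution with $B(h_0)=e^{i\pi/4}$. For $|s|\le h_0$,
\[
(\Im B^2)'\le-2(h_0-|s|)\,|\Im B^2|,
\]
so that $|B(-h_0)|^2\ge e^{2h_0^2}$. We normalize this solution at $-\infty$.
\end{proof}

\subsection{Phase conjugation}
We now fix $b_0$ so small that the lost energies and the bounds \eqref{err1} and
\eqref{err2} are at most $C\e+o(1)$. Let $b=b_{j_*}$ and $T=2Rt_{j_*}\max c$. Then
$b\asymp R^{-M\gamma}$ and $T\asymp R^{M+1}$. We put
\[
\mu_0=(b/T)^{1/2},\qquad\e_1=b+\Lambda/(bT).
\]
By \eqref{M}, and since $bT\gtrsim R$,
\begin{equation}\label{small}
\mu_0T^\rho\to0,\qquad\mu_0T\big(\e_1+\Lambda T^{-1/2}+\mu_0\big)\to0 .
\end{equation}
Let $\chi_1\in C_c^\infty((-\frac12,\frac12);[0,1])$ have total variation $2$ and
equal $1$ on $[-\frac{1-\e}2,\frac{1-\e}2]$. Let $\Omega$ be the union over
$J\in\J_{j_*}$ of the intervals $|E-E_J|\le(\frac12-\e)b$. Then
$|I\setminus\Omega|\le C\e$. For $E\in J$, set
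\[
\tau(E)=\alpha+2T(E-E_J)+\frac T{2b}(E-E_J)^2,\qquad
h(s)=h_0\chi_1\Big(\frac{E-E_J}b+\frac s{\sqrt{bT}}\Big).
\]
For $E\in\Omega$ and large $R$, let $\fa$ be given by Lemma \ref{model}, and let
\[
\zeta(E)=\fa(-\infty)e^{-i\tau(E)} .
\]
The essential point is that $\tau$, $\fa$ and $\zeta$ are the same for all beams.

Consider one beam \eqref{final}. We continue it by the same formula, and call it
$u^+$, on the range $Rt_{j_*}\le z\le CT$. By Lemma \ref{wkb}, $(H_0-E)u^+$ has size
$o(1/T)$ relative to $u^+$, because $N_{j_*}\to\infty$. Here and below, relative size
means size in units of $|A|z^{-(d-1)/2}\h$. Let
\[
\Phi(E,x)=\phi(E,x)+\varphi(E)-\tau(E).
\]
By \eqref{eik} and \eqref{final},
\[
\partial_E\Phi=cz+\varphi'-\tau',\qquad
\partial_E^2\Phi=-\frac Tb(1+O(\e_1)),\qquad
\partial_E^3\Phi=O\Big(\frac{\e_1T}{b^2}\Big).
\]
On each ray there is therefore a segment, contained in $T<cz<3T$, on which the
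equation $\partial_E\Phi(E',x)=0$ has a unique solution $E'(x)\in J$. This solution
runs through $J$ increasingly along the segment. We define $s=s(E,x)$, with the sign
of $E'-E$, by
\[
s^2=2\Phi(E'(x),x)-2\Phi(E,x).
\]
Taylor's formula and implicit differentiation give
\begin{equation}\label{s}
\begin{gathered}
s=\mu_0^{-1}(E'-E)(1+O(\e_1)),\qquad v\cdot\nabla s=\mu_0(1+O(\e_1)),\\
|\nabla s|\le C\mu_0,\qquad|\nabla^2s|\le C\mu_0/T .
\end{gathered}
\end{equation}
For the second formula we have used $v(\xi(E,\omega))\cdot\nabla(c(E',\omega)z)=1+O(b)$,
where $E'$ is held fixed.

Choose a component $w_k$ of $w$ that is bounded away from zero on the beam. Let $\Pi$
be the projection of $\C^n$ onto the $k$-th coordinate. On these segments, for
$y\in B_J$, we set
\[
W=2\Re\big(\mu(x)e^{2i\Phi(E'(x),x)}\big)\Pi,\qquad
\mu=h_0\mu_0\,\chi_1\Big(\frac{E'-E_J}b\Big)\,\overline{w_k(E',\omega)}^{\,-2}.
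\]
This is a real diagonal potential, and it does not depend on $E$. Consider
\[
u=\Re\big(\fa(s)e^{-i\tau}u^+\big),
\]
where $\fa(s)$ is extended as a constant before and after the segment. Before the
segment, $u=\Re(\zeta u^+)$.

Since $|s|\le C\sqrt{bT}$, it follows from \eqref{LZ} and \eqref{s} that
$\nabla_x\fa=O(\mu_0)$ and $\nabla_x^2\fa=O(\mu_0b)$. We apply \eqref{taylor} and use
that $H_0$ is real. Up to terms of relative size
$o(1/T)+O(\mu_0(b+\Lambda T^{-1/2}))$, the vector $(H_0+W-E)u$ is the real part of
\[
|A|z^{-\frac{d-1}2}a_J\Big(e^{i\Phi}\big[-i\fa'\,(\nabla s\cdot\nabla H_0)w
+\mu e^{is^2}\bar\fa\,\Pi\bar w\big]+e^{3i\Phi}\mu e^{is^2}\fa\,\Pi w\Big).
\]
The component of the square bracket along $w$ is
\[
-i\fa'\,v\cdot\nabla s+\mu\bar w_k^2e^{is^2}\bar\fa
=\mu_0\big(-i\fa'+h(s)e^{is^2}\bar\fa\big)+O(\mu_0\e_1)=O(\mu_0\e_1).
\]
The matrix $H_0(\xi)-E$ is invertible on $w^\perp$, and $H_0(3\xi)-E$ is invertible by
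Assumption \ref{ass} (3). We remove the rest of the bracket and the last term by
applying these inverses and subtracting the results from $u$. These corrections have
amplitudes of relative size $O(\mu_0)$, with gradients
$O(\mu_0(b+\Lambda T^{-1/2}))$. They therefore create errors of relative size
$O(\mu_0(b+\Lambda T^{-1/2}+\mu_0))$.

By \eqref{small}, all remaining errors have relative size $o(1/T)$. Summed over the
beams, they have norm $o(T^{-1/2})$, and we put them into $e'$.

\begin{proof}[Proof of Proposition \ref{key}]
Let $u_E=\Re(\zeta u^+)$ up to the mirrors, and continue it as above. Behind the
mirrors it equals $\Re(\fa(+\infty)e^{-i\tau}u^+)$, and we cut it off at $z\asymp T$.
The factor $\fa(+\infty)e^{-i\tau}$ is common to all beams. So the summation rule
bounds $\N$ of the cutoff error by $C_\e e^{Ch_0-h_0^2}$. This is at most $\e$ if we
fix $h_0$ large.

Together with \eqref{err1} and \eqref{err2}, this gives $\N(e)\le C\e$ for large $R$.
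The amplitudes of $u_E$ are bounded in $L^2(d\omega)$, and hence
$\|u_E\|\le C_\e T^{1/2}$.

It remains to estimate $W$. In Section \ref{branches} it is $O(1/R)$ and is supported
in $|x|\asymp R$. In Section \ref{energies}, \eqref{Wbound} gives
\[
z^\rho|W|\lesssim\Lambda z^{\rho-1}+\Lambda\Theta R^{\rho-1}t^{\rho-(1+\gamma)/2}
\to0,
\]
since $2\rho<1+\gamma$ and $\Lambda\Theta\le R^{(1-\rho)/2}$. In the mirrors,
$z^\rho|W|\lesssim\mu_0T^\rho\to0$. Thus $\|W\|_\rho\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\begin{prop}\label{dense}
Let $V_0$ be finitely supported, let $f\in\HS$ be real, and let $\e>0$. There are $W$
with $\|W\|_\rho<\e$ and $\eta\in(0,\e)$ such that, for $H=H_0+V_0+W$,
\begin{equation}\label{goal}
\int_I\min(1,\|f\|_{E,\eta})\,dE<\e .
\end{equation}
\end{prop}

\begin{proof}
It is enough to obtain the bound $C\e^{1/2}$, where $C$ depends only on $I$. Let
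$H_1=H_0+V_0$, $f_1=E^{\rm ac}_{H_1}(I)f$ and $f_2=f-f_1$. Both vectors are real.

The spectral measure $m$ of $f_2$ for $H_1$ is singular on $I$. So there is
$F\in C_c(I;[0,1])$ with $\int_I(1-F)\,dE\le\e$ and $\int F\,dm\le\e$. As
$\|W\|_\rho\to0$ and $\eta\to0$, we have
$\int F\|f_2\|^2_{E,\eta}\,dE\to\pi\int F\,dm$. This gives the required bound for
$f_2$.

We turn to $f_1$. Since $V_0$ has finite rank, the wave operators for the pair
$(H_1,H_0)$ exist and are complete \cite[Theorem XI.8]{RS}. Hence there is an
admissible $g_1$ such that $g=e^{-it_*H_0}g_1$ satisfies
$\|e^{-it_*H_1}f_1-g\|\le\e$ for all large $t_*$. The vector $g$ is admissible, and
\[
V_0u^0_E=i\int_0^\infty e^{isE}V_0e^{-i(s+t_*)H_0}g_1\,ds .
\]
By nonstationary phase, this vector and its derivative in $E$ are $O(t_*^{-\infty})$.
Using Lemma \ref{loss}, we fix $t_*$ so large that $\N(V_0u^0)\le\e$.

Now apply Proposition \ref{key}. For large $R$ we have
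$\|e^{-it_*H}f_1-g\|\le2\e$, and therefore
\[
(H-E)u_E=\Re(\zeta e^{-it_*H}f_1)+\tilde e_E+e_E',\qquad\N(\tilde e)\le C\e .
\]
Since $H$ and $f_1$ are real,
\[
\Re(\zeta e^{-it_*H}f_1)=\Re(\zeta e^{-it_*E})f_1+(H-E)f_E,\qquad
\|f_E\|\le t_*\|f\| .
\]
It follows from \eqref{basic} that
\[
|\Re(\zeta e^{-it_*E})|\,\|f_1\|_{E,\eta}
\le\eta^{1/2}\big(C_\e T^{1/2}+t_*\|f\|\big)+\eta^{-1/2}\|e_E'\|
+\|\tilde e_E\|_{E,\eta}.
\]
We take $\eta=\e^2/(C_\e^2T)$. For large $R$, the first two terms on the right add up
to at most $2\e$. By averaging over $\alpha$, we can choose $\alpha$ so that
$|\Re(\zeta e^{-it_*E})|\ge\e^{1/2}$ outside a subset of $\Omega$ of measure at most
$C\e^{1/2}$. On the rest of $\Omega$, the $L^2(dE)$ norm of $\|f_1\|_{E,\eta}$ is at
most $C\e^{1/2}$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $f$, $I$ and $\e$. The set of $V\in X_\rho$ for which \eqref{goal} holds for
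$H=H_0+V$, with some $\eta<\e$, is open. It is dense by Proposition \ref{dense},
because finitely supported potentials are dense in $X_\rho$. We intersect these sets
over the standard basis vectors $f$, the compact intervals $I\subset\Gamma$ with
rational ends, and $\e=1/l$, $l\in\mathbb N$. The result is a dense $G_\delta$ set.

As $\eta\to0$, the function $\pi^{-1}\|f\|_{E,\eta}^2$ converges almost everywhere to
the density of the absolutely continuous part of the spectral measure of $f$. For $V$
in the intersection, this density vanishes almost everywhere on $\Gamma$, for every
basis vector $f$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Up to an affine change of the energy, $\lambda=\sum_j\cos\xi_j$. We check
Assumption \ref{ass} with $\Gamma=\R$. Write $c_j=\cos\xi_j$ and $s_j=\sin\xi_j$. Let
$\mathcal G$ be the set where none of the following vanishes:
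\begin{gather*}
s_jc_j,\qquad\sum_js_j^2/c_j,\qquad c_1s_1^2+c_2s_2^2,\qquad
\sum_j(\cos3\xi_j-c_j),\\
c_is_j^2+c_js_i^2\quad(i\ne j).
\end{gather*}
It is open and has full measure. Conditions (1) and (3) are immediate.

The vector field $X=\sum_j\tan\xi_j\,\partial_j$ satisfies $Xv=v$, and
$|v|\,X(Q/|v|)$ is the restriction of $\operatorname{diag}(1/c_j)$ to $v^\perp$. This
form is nonzero on $s_2e_1-s_1e_2$, which gives (2).

Two distinct points with the same $v$ differ by $\xi_j\mapsto\pi-\xi_j$ for $j$ in a
nonempty set $\mathcal A$. Take $i\in\mathcal A$ and $j\neq i$. On the vector
$s_je_i-s_ie_j$, their forms $Q$ differ by $\pm2c_is_j^2$ or by
$\pm2(c_is_j^2+c_js_i^2)$. This gives (4).

(2) The lowest band function attains its minimum $0$ only at $\xi=0$. There it is
simple and has a positive definite Hessian (see \cite{KoS}). For small $E_1$, the set
$\Ferm((0,E_1))$ is thus its graph over a small punctured neighbourhood of $0$. On
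this neighbourhood $Q$ is definite, $\xi\mapsto v$ is injective, and
$\lambda(3\xi)>\lambda(\xi)$, while the other eigenvalues stay away from $0$. Along a
curve on which $v/|v|$ is constant, the derivative of $Q/|v|$ with respect to $|v|$ is
$-Q|v|^{-2}+O(|v|^{-1})\ne0$. So Assumption \ref{ass} holds with $\Gamma=(0,E_1)$.
\end{proof}

\end{document}
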